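# Which sets are essential spectra of half-line Schrödinger operators? A converse to the Eichinger–Lukić theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eichinger and Lukić proved that, for a uniformly locally integrable potential, the Martin function of the essential spectrum has a two-term expansion at infinity. We replace the uniform bound by semiboundedness and finite mean, prove the converse in this class, and show that the expansion is equivalent to the convergence of an explicit series of capacities. At the next order, we characterize all essential spectra of potentials with finite mean square.

## 1. Results

For real $V\in L^1_{\rm loc}[0,\infty)$, let $L_V=-d^2/dx^2+V$ on $L^2(0,\infty)$, with a Dirichlet condition at $0$. All potentials considered are limit point at $\infty$ (see §3).

A closed set $E\subset\mathbb R$ that is bounded below is *Akhiezer–Levin* if it is non-polar and the Martin function $M_E$ of $\mathbb C\setminus E$ at $\infty$ can be normalized by $M_E(z)\sim\sqrt{-z}$ as $z\to-\infty$. We write $\kappa=\sqrt{-z}$. Expansions are understood as $z\to\infty$ in every sector $\varepsilon\le\arg z\le 2\pi-\varepsilon$.

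### Previous results

Eichinger and Lukić [EL, Theorems 1.1, 1.2] proved that if
$$\sup_{x\ge0}\int_x^{x+1}|V|<\infty, \tag{1.1}$$
then $E=\sigma_{\rm ess}(L_V)$ is Akhiezer–Levin,
$$M_E(z)=\operatorname{Re}\Big(\kappa+\frac{a_E}{2\kappa}\Big)+o(|\kappa|^{-1}), \tag{1.2}$$
and $a_E\le\liminf_{X\to\infty}X^{-1}\int_0^XV$. The Dirac analogue [EGL] also assumes a uniform local bound.

Marchenko and Ostrovskii [MO] characterized the spectra of periodic operators. Kotani [Ko] and Carmona–Kotani [CK] studied the inverse problem for the Floquet exponent of stationary random operators. Capacity criteria for the leading term of the Martin function appear in [CT, An]. I know of no previous converse to the theorem of [EL], no version without a uniform local bound, and no capacity criterion for (1.2).

### New results

For a closed set $E\subset\mathbb R$ and an integer $n\ge0$, put
$$\delta_n(E)=1-2\operatorname{cap}\{\cos\pi\sqrt\lambda:\ \lambda\in E\cap[n^2,(n+1)^2]\}\in[0,1],$$
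where cap is logarithmic capacity. Define the lower mean of $V$ by
$$\underline m(V)=\liminf_{X\to\infty}\frac1X\int_0^\infty V\chi_X^2,\qquad \chi_X(x)=\min\{1,(X+1-x)_+\}.$$
The integral is a weighted average of $\int_0^xV$ over $x\in[X,X+1]$. Thus $\underline m(V)\le\limsup X^{-1}\int_0^XV$, and under (1.1) we have $\underline m(V)=\liminf X^{-1}\int_0^XV$.

**Theorem 1.** *For a closed set $E\subset\mathbb R$ that is bounded below, the following are equivalent.*

- (a) *$E$ is Akhiezer–Levin and (1.2) holds for some real $a_E$.*
- (b) *$\sum_n\delta_n(E)<\infty$.*
- (c) *$E=\sigma_{\rm ess}(L_V)$ for some $V\in L^1_{\rm loc}$ with $L_V$ bounded below and $\underline m(V)<\infty$.*
- (d) *$E=\sigma_{\rm ess}(L_V)$ for some $V\in C^\infty[0,\infty)$ such that $L_V$ is bounded below and $X^{-1}\int_0^XV$ has a finite limit.*

*Every $V$ in (c) satisfies $a_E\le\underline m(V)$, and the limit in (d) can be taken equal to $a_E$.*

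So (1.2) is an exact characterization, and $a_E$ is the minimal mean among semibounded operators with essential spectrum $E$.

The cutoff $\chi_X$ cannot be dropped. If $V=p'+p^2$ with $p\in L^2$ smooth and $p(n)=-n^2$, then $L_V\ge0$ but $\liminf X^{-1}\int_0^XV=-\infty$.

**Theorem 2.** *Let $E\subset\mathbb R$ be any closed set and $E_+=E\cap[0,\infty)$. The following are equivalent.*

- (a) *$E_+$ is Akhiezer–Levin and, for some real $a_{E_+},b_{E_+}$,*
$$M_{E_+}(z)=\operatorname{Re}\Big(\kappa+\frac{a_{E_+}}{2\kappa}-\frac{b_{E_+}}{8\kappa^3}\Big)+o(|\kappa|^{-3}). \tag{1.3}$$
- (b) *$\sum_n n^2\delta_n(E)<\infty$.*
- (c) *$E=\sigma_{\rm ess}(L_V)$ for some $V$ with $\liminf X^{-1}\int_0^XV^2<\infty$.*
- (d) *$E=\sigma_{\rm ess}(L_V)$ for some $V$ such that $X^{-1}\int_0^XV^2$ has a finite limit.*

*The limit in (d) can be taken equal to $b_{E_+}$. If $E\subset[0,\infty)$, every $V$ in (c) satisfies $b_E\le\liminf X^{-1}\int_0^XV^2$.*

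In particular, bounded potentials always give a third term in the expansion.

**Corollary 3.** *If $\liminf X^{-1}\int_0^XV^2<\infty$, the components $G$ of $(0,\infty)\setminus\sigma_{\rm ess}(L_V)$ have square-summable lengths. If also $\sigma_{\rm ess}(L_V)\subset[0,\infty)$, then*
$$\sum_G|G|^2\le2\liminf_{X\to\infty}\frac1X\int_0^XV^2 .$$

**Theorem 4.** *Under (1.1), $\delta_n(\sigma_{\rm ess}(L_V))=O(n^{-2})$, and the remainder in (1.2) is $O(|\kappa|^{-2})$.*

Theorem 4 shows that a converse requires leaving the class (1.1). Remove from $[0,\infty)$ the intervals $|\sqrt\lambda-2^m-\frac12|<\frac1{2m}$, $m\ge2$. Then $\delta_{2^m}=1-\cos\frac{\pi}{2m}$ and all other $\delta_n$ vanish. This set satisfies (1.2), but it is not the essential spectrum of any potential obeying (1.1). We do not characterize the smaller family of sets arising from (1.1).

**Borrowed ideas.** Comparing limiting growth rates with the Martin function comes from [EL]. Applying trace formulas to truncated potentials follows Deift and Killip [DK]. Dirichlet integrals of comb maps appear in [KK], and the Miura representation of semibounded operators is studied in [KPST]. Taking limits of finite-gap potentials under trace-formula bounds is in the spirit of [Ko, CK].

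## 2. Potential theory

Write $k=t+iy$. Let $P[g]$ be the Poisson integral of a function or measure $g$ on $\mathbb R$, extended evenly in $y$.

For open $U\subset\mathbb R$, let $\Omega_U=(\mathbb C\setminus\mathbb R)\cup U$. Let $M^U$ be the least harmonic majorant of the subharmonic function $|y|$ on $\Omega_U$, with $M^U\equiv\infty$ if there is none. Every superharmonic majorant of $|y|$ on $\Omega_U$ majorizes $M^U$ [AG, §3.6]. Put $v_U=M^U$ on $U$ and $v_U=0$ on $\mathbb R\setminus U$. Both $M^U$ and $v_U$ increase with $U$.

Call $U$ *elementary* if it is a finite union of bounded intervals with disjoint closures. Then $M^U=\operatorname{Im}\theta$ in $\mathbb C_+$, where $\theta(k)=k+O(1/k)$ is the Schwarz–Christoffel map of $\mathbb C_+$ onto a half-plane with vertical slits, the slits being the images of the components of $U$. The function $\operatorname{Re}\theta$ is nondecreasing on $\mathbb R$. The function $f=M^U-y=P[v_U]$ is continuous on $\overline{\mathbb C_+}$ and satisfies
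$$f=0\ \text{ on }\mathbb R\setminus U,\qquad -\partial_yf=1\ \text{ on }U. \tag{2.1}$$
Its gradient is $O(|k|^{-2})$ at infinity and has only inverse square root singularities, at the endpoints of $U$. This justifies the uses of Green's formula below.

If elementary sets $U_j$ increase to an arbitrary open $U$, Harnack's theorem gives $M^{U_j}\uparrow M^U$. Hence, for every open $U$,
$$M^U=|y|+P[v_U]\quad\text{on }\mathbb C\setminus\mathbb R. \tag{2.2}$$

For closed $E\subset\mathbb R$, put $U(E)=\{t\in\mathbb R:t^2\notin E\}$.

**Lemma 2.1.** *Let $E\subset[0,\infty)$ be closed and $v=v_{U(E)}$. Then $E$ is Akhiezer–Levin with (1.2) if and only if $\int v<\infty$. It is Akhiezer–Levin with (1.3) if and only if $\int(1+t^2)v<\infty$. In the respective cases,*
$$a_E=\frac2\pi\int_{\mathbb R}v\,dt,\qquad b_E=\frac8\pi\int_{\mathbb R}t^2v\,dt. \tag{2.3}$$

*Proof.* Let $U=U(E)$. If $M^U$ is finite, it is even in $k$, so $M^U(k)=h(k^2)$ with $h$ positive and harmonic on $\mathbb C\setminus E$. By (2.2), $h(-\kappa^2)\sim\kappa$ as $\kappa\to+\infty$. By [EL, Lemma 2.7], the existence of such an $h$ implies that $E$ is Akhiezer–Levin and $M_E\le h$.

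Conversely, if $E$ is Akhiezer–Levin, the Herglotz representation gives $M_E(k^2)\ge|y|$, so $M^U(k)\le M_E(k^2)$.

Thus $E$ is Akhiezer–Levin exactly when $M^U$ is finite, and then $M_E(k^2)=M^U(k)$. Since $v$ is even,
$$M_E(-\kappa^2)=\operatorname{Re}\Big(\kappa+\frac1\pi\int\frac{\kappa\, v(t)\,dt}{t^2+\kappa^2}\Big),\qquad 
\frac{\kappa}{t^2+\kappa^2}=\frac1\kappa-\frac{t^2}{\kappa(t^2+\kappa^2)}. \tag{2.4}$$
The moment conditions are necessary by monotone convergence along $\kappa\to+\infty$. They are sufficient by dominated convergence, since $|t^2+\kappa^2|\ge c(t^2+|\kappa|^2)$ in each sector. ∎

For $n\in\mathbb Z$ let $I_n=(n,n+1)$, and for open $U$ let
$$d_n(U)=1-2\operatorname{cap}\{\cos\pi t:t\in\overline{I_n}\setminus U\}.$$
Then $d_n(U(E))=d_{-n-1}(U(E))=\delta_n(E)$ for $n\ge0$.

**Proposition 2.2.** *Let $U\subset\mathbb R$ be open.*

1. *$d_n(U)\le C\int_{I_n}v_U$, with an absolute constant $C$.*
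2. *If $s\in\{0,1\}$ and $\sum_{n\in\mathbb Z}(1+n^2)^sd_n(U)<\infty$, then $\int(1+t^2)^sv_U<\infty$.*

*Proof.* Let $U'\subset U$ be nonempty and elementary, with non-integer endpoints. Write $v=v_{U'}$, $f=P[v]$ and $T=\int v$. By (2.1), $\int_{\mathbb C_+}|\nabla f|^2=T$.

The function $|y|+f$ is subharmonic in $\mathbb C$, and $f$ has integral $T$ on each horizontal line. Averaging over discs of radius $r$ gives $v\le r+T/r$, so
$$\|v\|_\infty\le2\sqrt T. \tag{2.5}$$

Fix $n$ for which $K=\{\cos\pi t:t\in\overline{I_n}\setminus U'\}$ is nonempty. Then $K$ is a finite union of nondegenerate intervals. Let $G_K$ be its Green function with pole at infinity, and put
$$w(k)=\frac1\pi G_K(\cos\pi k)-|y|,\qquad S=\frac1\pi\log\frac1{2\operatorname{cap}K}.$$
The function $w$ is nonnegative, bounded, harmonic in $\mathbb C_+$, and symmetric about each line $t=m$, $m\in\mathbb Z$. On the half-strip $\Pi_n=I_n\times(0,\infty)$, it has zero normal derivative on the sides and satisfies (2.1) for $U'$ on the base. It tends to $S$ as $y\to\infty$. Therefore
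$$\int_{I_n}w(t+iy)\,dt=S\ \text{ for all }y,\qquad \int_{\Pi_n}|\nabla w|^2=S .$$
Averaging the subharmonic function $w+|y|$ over discs gives
$$\|w\|_\infty\le r+2S/r\qquad(0<r\le1). \tag{2.6}$$

*Proof of 1.* We may assume $U\cap I_n\neq\emptyset$. Take $\overline{U'}\subset I_n$. Green's formula for $f$ and $w$ on $\Pi_n$ gives
$$S-T=-\int_{\rm sides}w\,\partial_\nu f .$$
Since $v$ is supported in $I_n$, the derivative $\partial_tf$ has constant sign on each side. Put $\tilde f=\operatorname{Re}(\theta(k)-k)$. The Cauchy–Riemann equations yield
$$S-T\le\|w\|_\infty\big(|\tilde f(n)|+|\tilde f(n+1)|\big).$$

On $\mathbb R$, the functions $\tilde f$ and $v$ are conjugate, so $\|\tilde f\|_2^2=\|v\|_2^2\le2T^{3/2}$. Since $\tilde f(t)+t$ is nondecreasing, $\|\tilde f\|_2^2\ge|\tilde f(t_0)|^3/3$ for every real $t_0$. Thus $|\tilde f|\le2\sqrt T$ on $\mathbb R$, and (2.6) gives
$$S-T\le4\sqrt T\,(r+2S/r).$$
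If $T\le1/256$, take $r=16\sqrt T$ to get $S\le130T$. Then $d_n(U')=1-e^{-\pi S}\le130\pi T$. If $T>1/256$, this last bound is trivial.

Now let $U'\uparrow U\cap I_n$. We have $T\le\int_{I_n}v_U$. Also $d_n(U')\to d_n(U)$, because capacity is continuous along decreasing compact sets and is unaffected by the two points $\pm1$.

*Proof of 2.* Write $d_n=d_n(U)$, and choose $N\ge1$ with $d_n\le\frac12$ for $|n|\ge N$. For these $n$ we have $S\le-\pi^{-1}\log(1-d_n)\le d_n$. For $\phi$ bounded and Lipschitz on $\Pi_n$, Green's formula gives
$$\int_{I_n}\phi v\,dt=\int_{\Pi_n}\nabla(\phi f)\cdot\nabla w\le\sqrt{d_n}\,\|\nabla(\phi f)\|_{L^2(\Pi_n)}. \tag{2.7}$$
The constants below are independent of $U'$.

Summing (2.7) with $\phi=1$ gives $\sum_{|n|\ge N}\int_{I_n}v\le C\sqrt T$. For $|n|<N$, the trace and Poincaré inequalities on $(-N,N+1)\times(0,1)$ give $|\int_{I_n}v-\int_{I_N}v|\le C\sqrt T$. Hence $T\le C\sqrt T$, so $T$ is bounded. Letting $U'\uparrow U$ proves the case $s=0$.

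For $s=1$, let $\omega=\sqrt{1+t^2}$, $\phi=\omega(t)(1-y)_+$ and $T_1=\int\omega^2v<\infty$. Testing (2.1) against $\phi^2f$ gives
$$\int_{\mathbb C_+}|\nabla(\phi f)|^2=T_1+\int_{\mathbb C_+}|\nabla\phi|^2f^2\le T_1+2\int_0^1\|\omega f(\cdot+iy)\|_2^2\,dy.$$
Multiplication by $e^{-y|\xi|}$ is bounded on $H^1(\mathbb R)$, uniformly for $0\le y\le1$. By the Fourier transform and (2.5),
$$\|\omega f(\cdot+iy)\|_2^2\le C\|\omega v\|_2^2\le C\|v\|_\infty T_1\le CT_1 .$$
Multiply (2.7) by $\sup_{I_n}\omega$ and sum over $|n|\ge N$. This gives
$$T_1\le CT+C\Big(\sum n^2d_n\Big)^{1/2}\sqrt{T_1}.$$
So $T_1$ is bounded, and we let $U'\uparrow U$. ∎

**Proof of (a)⇔(b) in Theorems 1 and 2.** For Theorem 2, and for Theorem 1 when $E\subset[0,\infty)$, combine Lemma 2.1 and Proposition 2.2.

In particular, among closed subsets of $[0,\infty)$, condition (a) of Theorem 1 is unaffected by changes on a bounded interval. This condition is translation invariant, so the same holds among all closed sets bounded below. Hence it holds for $E$ exactly when it holds for $E_+$. Finally, $\delta_n(E)=\delta_n(E_+)$. ∎

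## 3. Operator preliminaries

Imposing a Dirichlet condition at an interior point is a rank-one change of the resolvent. A change of rank $r$ alters the dimension of the spectral subspace of a bounded open interval by at most $r$.

Let $V$ be limit point, fix $x_0\ge0$, and let $N_X(I)$ count the Dirichlet eigenvalues on $[x_0,X]$ lying in $I$. We use two standard facts.

- **(N1)** If a compact interval $I$ misses $\sigma_{\rm ess}(L_V)$, then $N_X(I)$ is bounded in $X$.
- **(N2)** If $I$ is open and $N_X(I)$ is bounded in $X$, then $I$ misses $\sigma_{\rm ess}(L_V)$.

The first follows from the rank bound. The second follows from strong resolvent convergence as $X\to\infty$.

**Lemma 3.1.** *There are absolute constants $\varepsilon_0\in(0,1)$ and $C$ with the following property. Let $u$ be a real solution of $u''=(V-\lambda)u$ on $J=[x-\ell,x]$. If $\ell\sup_{r\in J}|\int_r^x(V-\lambda)|\le\varepsilon_0$, then*
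$$u(x)^2+\ell^2u'(x)^2\le\frac C\ell\int_Ju^2 .$$

*Proof.* Scale to $\ell=1$. Put $\sigma(r)=\int_x^r(V-\lambda)$ and $u_1=u'-\sigma u$. Then $u'=\sigma u+u_1$ and $u_1'=-\sigma^2u-\sigma u_1$. By Gronwall's inequality, on $J$,
$$u(r)=u(x)+(r-x)u'(x)+O\big(\varepsilon_0(|u(x)|+|u'(x)|)\big).$$
The $L^2(J)$ norm of the affine part is comparable to $|u(x)|+|u'(x)|$. Take $\varepsilon_0$ small. ∎

If $\liminf X^{-1}\int_0^X|V|<\infty$, then $\int_{n-1}^n|V|$ is bounded along an infinite set of integers $n$. For two real solutions $u,\tilde u$ with Wronskian $1$, the lemma gives $\int_{n-1}^n(u^2+\tilde u^2)\ge c>0$ along that set. So $V$ is limit point.

If the quadratic form is bounded below on $C_c^\infty(0,\infty)$, then $V$ is limit point by Hartman's theorem [Ha], and $L_V$ has the same lower bound.

## 4. From the potential to the set

Let $W\in L^1(\mathbb R)$ be real and supported in an interval $J$ of length $X$. For $-d^2/dx^2+W$ on the line, let $A(k)$ be the reciprocal of the transmission coefficient. Let $-\eta_l^2$, with $\eta_l>0$, be the finitely many eigenvalues, and put $g=\log|A|$ on $\mathbb R$.

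By standard scattering theory, $kA(k)$ is entire, $g\ge0$, and
$$\log|A(k)|=P[g](k)+\sum_l\log\Big|\frac{k-i\eta_l}{k+i\eta_l}\Big|\qquad(y>0), \tag{4.1}$$
$$\operatorname{Re}\big(e^{-itX}A(t)\big)=D(t^2)\qquad(t\ne0), \tag{4.2}$$
where $D$ is half the trace of the transfer matrix across $J$. Moreover,
$$\frac2\pi\int g=\int W+4\sum\eta_l,\qquad \frac8\pi\int t^2g\le\int W^2,\qquad \sum\eta_l\le\frac12\int|W|. \tag{4.3}$$
The first two relations come from the Zakharov–Faddeev trace formulas [ZF]. For $W\in L^1$, the first follows from (4.1) and $A(i\kappa)=1+\frac1{2\kappa}\int W+O(\kappa^{-2})$. The second extends from smooth $W$ by Fatou's lemma. The third is the Lieb–Thirring inequality of [HLT].

**Proposition 4.1.** *Let $E\subset\mathbb R$ be closed and $U=U(E)$. Let $W_j$ be as above, supported in intervals $J_j$ of lengths $X_j\to\infty$. Assume:*

- (i) *for each compact interval $I\subset\mathbb R\setminus E$, the number of Dirichlet eigenvalues of $W_j$ on $J_j$ lying in $I$ is bounded in $j$;*
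- (ii) *$\int g_j+\sum_l\eta_{j,l}\le C_0X_j$ for some $C_0>0$.*

*Put $R=2\sqrt{C_0}$. Then, for every continuous $\varphi\ge0$,*
$$\liminf_j\frac1{X_j}\int\varphi g_j\ge\frac12\int\varphi\,v_{U\setminus[-R,R]}. \tag{4.4}$$
*If $E\subset(0,\infty)$, then also*
$$\liminf_j\frac1{X_j}\int\varphi g_j\ge\int\varphi\,v_U. \tag{4.5}$$

*Proof.* Pass to a subsequence that realizes the lower limit and along which $X_j^{-1}g_j\,dt$ converges vaguely to a finite measure $\gamma$. The lower limit is at least $\int\varphi\,d\gamma$.

On $\mathbb R\setminus\{0\}$, using a continuous branch of the argument, define
$$\vartheta_j(t)=tX_j-\arg A_j(t),\qquad \beta_j(t)=\frac1{X_j}\sum_l\frac{2\eta_{j,l}}{t^2+\eta_{j,l}^2}.$$
By (4.2), $D_j(t^2)=|A_j(t)|\cos\vartheta_j(t)$. The zeros of $D_j$ are the eigenvalues on $J_j$ for the self-adjoint Floquet condition with multiplier $i$. This problem differs from the Dirichlet problem by rank at most two.

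By (i), the oscillation of $\vartheta_j$ is therefore bounded in $j$ on every compact interval in $U\setminus\{0\}$. Hence
$$\vartheta_j'/X_j\to0\quad\text{in distributions on }U\setminus\{0\}. \tag{4.6}$$

For $c>0$, let $h_j=c|y|+X_j^{-1}P[g_j]$. By (4.1) and the Cauchy–Riemann equations, its distributional Laplacian on $\mathbb C\setminus\{0\}$ is the following measure on the real axis:
$$\Delta h_j=2\big(\vartheta_j'/X_j+\beta_j-1+c\big)\,dt. \tag{4.7}$$
Also $h_j\to h=c|y|+P[\gamma]$ in $L^1_{\rm loc}(\mathbb C)$. Indeed, the convergence is locally uniform off $\mathbb R$, and $X_j^{-1}P[g_j]$ has integral at most $C_0$ on every horizontal line.

Take $c=\frac12$ and $U'=U\setminus[-R,R]$. On $U'$ we have $\beta_j\le2C_0/t^2\le\frac12$. By (4.6) and (4.7), $h$ has a superharmonic representative on $\Omega_{U'}$. It majorizes $c|y|$, and hence $cM^{U'}$. By (2.2), $P[\gamma]\ge cP[v_{U'}]$. Letting $y\downarrow0$ gives $\gamma\ge c\,v_{U'}\,dt$, which proves (4.4).

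Now suppose $E\subset(0,\infty)$, and fix $K>0$. By (i) and Dirichlet decoupling at the endpoints of $J_j$, the number of $\eta_{j,l}\le K$ is bounded in $j$. Thus
$$\beta_j(t)\le \frac{C_K}{|t|X_j}+\frac{2C_0}{K^2},$$
so $\beta_j\to0$ locally uniformly on $\mathbb R\setminus\{0\}$. With $c=1$, the function $h$ is then superharmonic on $\Omega_U\setminus\{0\}$. Being nonnegative, it extends superharmonically across $0$. As before, $\gamma\ge v_U\,dt$. ∎

**Lemma 4.2.** *Let $V$ be limit point, with $E=\sigma_{\rm ess}(L_V)\subset(0,\infty)$. Suppose $V=p'+p^2$ on $[1,\infty)$, with $p$ real and locally absolutely continuous. Then*
$$\frac2\pi\int v_{U(E)}\le\liminf_{X\to\infty}\frac1X\int_1^Xp^2 .$$

*Proof.* Assume the lower limit is finite and attained along $Y_j\to\infty$. Let $p_j$ be continuous, equal to $p$ on $[1,Y_j]$, zero outside $J_j=[1-\varepsilon_j,Y_j+\varepsilon_j]$, and affine on the two remaining intervals. Put $W_j=p_j'+p_j^2$.

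The $L^1$ norm of $W_j$ on the two short intervals stays bounded as $\varepsilon_j\downarrow0$. So we can choose $\varepsilon_j\le1$ small enough that the Dirichlet problems on those intervals have no eigenvalue below $j$, and that $\int p_j^2\le\int_1^{Y_j}p^2+1$. Condition (i) follows from (N1) by decoupling at $1$ and $Y_j$.

The quadratic form of $W_j$ on the line is $\int|u'-p_ju|^2\ge0$, so there are no negative eigenvalues. By (4.3), $\frac2\pi\int g_j=\int p_j^2$. This gives (ii), and (4.5) with $\varphi=1$ finishes the proof. ∎

**Theorem 1: (c)⇒(a), and $a_E\le\underline m(V)$.** Adding a constant to $V$ adds the same constant to $a_E$ and to $\underline m(V)$. So assume $L_V\ge1$.

The Dirichlet solution $u$ at energy $0$ has no zeros in $(0,\infty)$. Put $p=u'/u$, so that $V=p'+p^2$. For $X\ge1$, integration by parts gives
$$\int_1^\infty V\chi_X^2=-p(1)-1+\int_1^\infty(p\chi_X-\chi_X')^2\ge\int_1^Xp^2-p(1)-1 .$$
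Apply Lemmas 4.2 and 2.1. ∎

**Theorem 2: (c)⇒(b), and the inequality for $b_E$.** Let $X_j$ realize $B=\liminf X^{-1}\int_0^XV^2$, and put $W_j=V\mathbf 1_{[0,X_j]}$. Condition (i) is (N1). Condition (ii) follows from (4.3), since $\int|W_j|=O(X_j)$.

By (4.3) and (4.4), $\int t^2v_{U\setminus[-R,R]}<\infty$. Proposition 2.2(1) gives (b).

If $E\subset(0,\infty)$, then (4.5), (4.3) and (2.3) give $b_E\le B$. If $E\subset[0,\infty)$, apply this to $V+\varepsilon$. Re-expanding (1.3) shows that $b_{E+\varepsilon}=b_E+2\varepsilon a_E+\varepsilon^2\ge b_E$. Thus $b_E\le(\sqrt B+\varepsilon)^2$ for every $\varepsilon>0$. ∎

**Proof of Corollary 3.** Let $E=\sigma_{\rm ess}(L_V)$. By (b) of Theorem 2, each component $G=(\alpha,\beta)$ is bounded. Comparison with the single interval $(\sqrt\alpha,\sqrt\beta)$ gives
$$v_{U(E)}(t)\ge\sqrt{(t-\sqrt\alpha)(\sqrt\beta-t)}$$
on that interval. The interval and its reflection therefore contribute at least $(\beta-\alpha)^2/2$ to $b_{E_+}$ in (2.3). Hence $\sum|G|^2\le2b_{E_+}$, and the inequality for $b_E$ completes the proof. ∎

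**Proof of Theorem 4.** Take $W=V\mathbf 1_{[0,X]}$ with $X\to\infty$. Proposition 4.1 applies as above.

For $y>0$, the Jost–Pais formula says that $A(k)=\det(1+\mathcal B)$, where $\mathcal B$ has kernel
$$\frac i{2k}\operatorname{sgn}W(x)\,|W(x)|^{1/2}e^{ik|x-x'|}|W(x')|^{1/2}.$$
Also $\log|\det(1+\mathcal B)|\le\operatorname{Re}\operatorname{tr}\mathcal B+\frac12\|\mathcal B\|_{HS}^2$ (see [Si] for both facts). At $k=n+i$ with $n\geq1$, condition (1.1) gives
$$\log|A(k)|\le\frac{\int W}{2|k|^2}+\frac1{8|k|^2}\iint|W(x)W(x')|e^{-2|x-x'|}\,dx\,dx'\le\frac{CX}{n^2}.$$
Each term of the sum in (4.1) is at least $-2\eta_l/n^2$. By (4.3), $P[g](n+i)\le CX/n^2$.

Apply (4.4) with $\varphi$ the Poisson kernel at $n+i$, and then Proposition 2.2(1). This gives $\delta_n=O(n^{-2})$.

The claim about the remainder is translation invariant, so assume $E\subset(0,\infty)$. Now (4.5) gives $\int_{I_n}v_{U(E)}=O(n^{-2})$. By (2.4), the remainder is bounded by
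$$\frac C{|\kappa|}\sum_{n\ge0}\frac1{n^2+|\kappa|^2}=O(|\kappa|^{-2}).\qquad∎$$

## 5. From the set to the potential

In both theorems (d)⇒(c) is immediate. It remains to prove (a)⇒(d), with the stated limits. We first construct a potential $V^0$ with the correct mean and with essential spectrum contained in $E$. We then add the missing part of $E$.

### 5.1. Finite-gap approximation

Let $F\subset[0,\infty)$ be a finite union of nondegenerate closed intervals, one of them unbounded. We use the following classical facts [DMN, JM].

There is a smooth quasi-periodic potential $Q$, bounded with all its derivatives, whose whole-line spectrum is $F$. For $z<\min F$, its Weyl function $m(x,z)$ is real and bounded in $x$, satisfies $m'+m^2=Q-z$, and has spatial mean $\langle m(\cdot,z)\rangle=-M_F(z)$. Averaging the uniform expansion
$$m=-\kappa-\frac Q{2\kappa}-\frac{Q'}{4\kappa^2}+\frac{Q^2-Q''}{8\kappa^3}+O(\kappa^{-4})$$
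gives
$$\langle Q\rangle=a_F,\qquad\langle Q^2\rangle=b_F. \tag{5.1}$$

Exhaust $U(E)$ by an increasing sequence of symmetric elementary sets. These have the form $U(F_j)$, with $F_j$ as above and $F_j\downarrow E_+$. Let $Q_j$ be corresponding potentials. Dirichlet decoupling gives:

**(F)** If a compact interval $I$ misses $E_+$, then for all large $j$, every translate of $Q_j$ has at most two Dirichlet eigenvalues in $I$, on any bounded interval.

We also need a choice of origin. If $H\ge0$ is continuous with mean at most $B$, and $\varepsilon>0$, then some translate of $H$ satisfies
$$\int_0^xH\le(B+\varepsilon)x\quad\text{for all }x\ge0. \tag{5.2}$$
To see this, move the origin to a maximum point on $[0,\infty)$ of $\int_0^xH-(B+\varepsilon)x$, which tends to $-\infty$.

### 5.2. The potential $V^0$ for Theorem 2

Let $b=b_{E_+}$. By (2.3) and (5.1), $\langle Q_j^2\rangle\le b$. Translate $Q_j$ so that $\int_0^xQ_j^2\le(b+1/j)x$ for all $x\ge0$. A subsequence converges weakly in $L^2_{\rm loc}$ to some $V^0$ with $\int_0^x(V^0)^2\le bx$.

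Dirichlet eigenvalues on a fixed interval are continuous under weak $L^2$ convergence [PT, Chapter 2]. So (F) and (N2) give $E^0:=\sigma_{\rm ess}(L_{V^0})\subset E_+$. By §4 and (2.3),
$$\liminf_{x\to\infty} \frac1x\int_0^x(V^0)^2\ge b_{E^0}\ge b.$$
Thus $x^{-1}\int_0^x(V^0)^2\to b$.

### 5.3. The potential $V^0$ for Theorem 1

After a shift, assume $E\subset[1,\infty)$ and $\min F_j>0$. Let $a=a_E$, and let $q_j=m_j(\cdot,0)$, where $m_j$ is the Weyl function of $Q_j$. Then $Q_j=q_j'+q_j^2$ and $\langle q_j^2\rangle=a_{F_j}\le a$.

Translate using (5.2) and pass to a subsequence. We obtain $q_j\to q$ weakly in $L^2_{\rm loc}$, with
$$\int_0^xq^2\le ax\qquad(x\ge0). \tag{5.3}$$

**Claim.** *If $p$ is smooth and $\int_0^x(p-q)$ converges as $x\to\infty$, then $\sigma_{\rm ess}(L_{p'+p^2})\subset E$.*

*Proof.* The operator is nonnegative, hence limit point. Put $\varrho=\exp(2\int_{x_0}^xp)$. By the substitution $u=\varrho^{1/2}f$, the Dirichlet eigenvalues of $p'+p^2$ on $[x_0,X]$ are the min-max values of
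$$\int|f'|^2\varrho\Big/\int|f|^2\varrho,\qquad f\in H_0^1(x_0,X).$$
The same holds with $q_j$ in place of $p$.

Given $\varepsilon>0$, take $x_0$ large. For each $X$ and all sufficiently large $j$, we then have $|\int_{x_0}^x(p-q_j)|\le\varepsilon$ on $[x_0,X]$. Corresponding eigenvalues of $p'+p^2$ and $Q_j$ thus have ratio between $e^{-4\varepsilon}$ and $e^{4\varepsilon}$.

If $\lambda\notin E$ and $\varepsilon$ is small, (F) shows that a fixed neighbourhood of $\lambda$ contains at most two eigenvalues of $p'+p^2$, for every $X$. Apply (N2). ∎

Let $e_n=\int_n^{n+1}q^2\le a(n+1)$. Choose positive integers $N_n$ with $e_n/N_n\to0$. Let $\bar q$ be obtained by averaging $q$ over each of $N_n$ equal subintervals of $[n,n+1]$. By Cauchy–Schwarz, on $[n,n+1]$,
$$\Big|\int_0^x(\bar q-q)\Big|\le\sqrt{e_n/N_n},\qquad|\bar q|\le\sqrt{e_nN_n},\qquad\int_n^{n+1}\bar q^{\,2}\le e_n .$$
Put $p=\zeta\bar q$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta$ vanishes near all partition points, and $\int_0^\infty|p-\bar q|<\infty$.

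The Claim applies to $p$. Lemma 4.2 and the monotonicity of $v_U$ give $\liminf x^{-1}\int_0^xp^2\ge a$. Since $\int_0^xp^2\le\int_0^{x+1}q^2$, (5.3) yields
$$\lim_{x\to\infty}\frac1x\int_0^xp^2=\lim_{x\to\infty}\frac1x\int_0^xq^2=a. \tag{5.4}$$

First use $N_n=(n+1)^2$. Then (5.4) shows that $e_n=o(n)$. We may therefore repeat the construction with $N_n=n+1$, which gives in addition $p(x)=o(x)$.

With this second choice, $V^0=p'+p^2$ is smooth, $L_{V^0}\ge0$, $\sigma_{\rm ess}(L_{V^0})\subset E$, and $x^{-1}\int_0^xV^0\to a$.

### 5.4. Filling in the essential spectrum

The following proposition, applied to these potentials $V^0$, completes the proofs of Theorems 1 and 2.

**Proposition 5.1.** *Let $s\in\{1,2\}$, and suppose $x^{-1}\int_0^x(V^0)^s\to B\in\mathbb R$. Let $E\supset\sigma_{\rm ess}(L_{V^0})$ be closed. If $s=1$, assume also that $V^0$ is smooth and that $L_{V^0}$ and $E$ are bounded below.*

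*Then there is $V$ with $\sigma_{\rm ess}(L_V)=E$ and $x^{-1}\int_0^xV^s\to B$. If $s=1$, then $V$ is smooth and $L_V$ is bounded below.*

*Proof.* We use the Gelfand–Levitan double commutation formula [GT, KST]. Let $W$ be a limit point potential with Dirichlet spectral measure $\mu$, and let $\lambda\in\mathbb R\setminus\sigma(L_W)$. Let $u$ solve $u''=(W-\lambda)u$ with $u(0)=0$, $u'(0)=1$. For $c>0$, put
$$\tau=1+c\int_0^xu^2,\qquad W_c=W-2(\log\tau)''.$$
Then $W_c$ is limit point, and its spectral measure is $\mu$ plus a point mass $c$ at $\lambda$.

*Step 1: one insertion.* Suppose $x^{-1}\int_0^xW^s\to B$, and put $R_c(x)=\int_0^x(W_c^s-W^s)$. We claim that
$$\sup_{0<c\le1}|R_c(x)|=o(x). \tag{5.5}$$

Set $\phi=u\sqrt{c/\tau}$ and $\psi=u'\sqrt{c/\tau}$. Then
$$W_c=W-2(\phi^2)',\qquad\phi'=\psi-\tfrac12\phi^3,\qquad\psi'=(W-\lambda)\phi-\tfrac12\phi^2\psi .$$
Differentiation and evaluation at $0$ verify that
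$$R_c=-2\phi^2\quad(s=1),\qquad R_c=4\big(c-\psi^2+\phi^3\psi-\tfrac13\phi^6-\lambda\phi^2\big)\quad(s=2).$$
Whenever Lemma 3.1 applies on $[x-\ell,x]$, it gives $\phi(x)^2\le C/\ell$ and $\psi(x)^2\le C/\ell^3$, uniformly in $c$.

If $s=1$, convergence of the mean implies
$$\omega(x):=1+\sup_{x-1\le r\le x}\Big|\int_r^x(W-\lambda)\Big|=o(x),$$
and we take $\ell=\varepsilon_0/\omega(x)$. If $s=2$, it implies
$$\omega(x):=1+\int_{x-1}^x(W-\lambda)^2=o(x),$$
and we take $\ell=\varepsilon_0\,\omega(x)^{-1/3}$. In both cases the lemma applies for $x\geq1$ and gives $|R_c(x)|\le C_\lambda\,\omega(x)$. This proves (5.5).

As $c\downarrow0$, we have $W_c-W\to0$ locally uniformly, with all derivatives if $W$ is smooth. Together with (5.5), this gives
$$\sup_{x\ge0}\frac{|R_c(x)|}{1+x}\to0\qquad(c\downarrow0).$$

*Step 2: infinitely many insertions.* Let $E^0=\sigma_{\rm ess}(L_{V^0})$, and assume $E\ne E^0$. Choose distinct points $\lambda_i\notin\sigma(L_{V^0})$ with $\operatorname{dist}(\lambda_i,E)<1/i$ that accumulate at every point of $E\setminus E^0$. This is possible because the spectrum is discrete outside $E^0$.

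Obtain $V^i$ from $V^{i-1}$ by inserting $\lambda_i$ with mass $c_i\le2^{-i}$. By Step 1, each $V^i$ has the same limit $B$, and $c_i$ can be chosen so small that
$$\Big|\int_0^x\big((V^i)^s-(V^{i-1})^s\big)\Big|\le2^{-i}(1+x)\ \ (x\ge0),\qquad\|V^i-V^{i-1}\|_{C[0,i]}\le2^{-i}.$$
If $s=1$, use the $C^i[0,i]$ norm in the second condition.

The $V^i$ converge locally uniformly to a potential $V$, which is smooth if $s=1$. Dominated convergence for series gives $x^{-1}\int_0^xV^s\to B$.

If $s=1$, the operators $L_{V^i}$ have a common lower bound, which passes to the form of $V$ on $C_c^\infty(0,\infty)$. So in both cases $V$ is limit point by §3. The Weyl disks of $V$ shrink to a point, so the Weyl functions of $V^i$ converge to that of $V$.

The spectral measure of $V$ is therefore that of $V^0$ plus the point masses $c_i$ at $\lambda_i$. The non-isolated points of its support are the points of $E^0$ and the accumulation points of $(\lambda_i)$. Together these form exactly $E$. ∎
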